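# On the complexity of closed oriented surfaces in the 3-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how hard it is to tell apart closed connected surfaces in $\mathbb S^3$. We prove that deciding whether two of them are ambient isotopic is PSPACE-hard, already for handlebody knots with homeomorphic complements. The same holds for deciding whether a handlebody knot is reducible, whether it is chiral, and whether the two sides of a surface can be exchanged. In particular, no complete invariant of surfaces is computable in polynomial time unless P = PSPACE. The proof assigns a handlebody knot to each solution of a Boolean formula, and recovers from its fundamental span the connected component of that solution.

## 1. Introduction

Waldhausen's theorem [Wa] implies that a knot is determined by its group and peripheral system, and the work of Haken, Hemion and Matveev [Ma] gives an algorithm to compare two knots. Bellettini, Paolini and Wang [BPW] extended the first result to connected closed oriented surfaces $\Sigma\subset\mathbb S^3$. Such a surface, with its inside $E$ and outside $F$, is called a *scene*. They showed that the diagram
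$$\pi_1(E)\leftarrow\pi_1(\Sigma)\rightarrow\pi_1(F),$$
together with the intersection form of $\Sigma$, determines the scene. This is the *fundamental span*.

Since diagrams of groups are difficult to compare, much of [BPW] is devoted to extracting computable invariants from the span. These detect the chirality of some knots and separate some handlebody knots with homeomorphic complements, in partial answer to a question of Motto [Mo]. One would like an invariant that is both complete and efficient. We show that, under the usual assumptions of complexity theory, there is none.

**Theorem 1.1.** *Each of the following problems is PSPACE-hard under polynomial-time many-one reductions.*

1. *Given two handlebody knots with homeomorphic complements, decide whether they are ambient isotopic.*
2. *Given a handlebody knot, decide whether it is reducible.*
3. *Given a handlebody knot, decide whether it is chiral.*
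4. *Given a scene with homeomorphic sides, decide whether it is swappable.*

**Corollary 1.2.** *Unless* P = PSPACE, *no complete invariant of handlebody knots, or of scenes, can be computed and compared in polynomial time. Unless* NP = PSPACE, *neither equivalence nor inequivalence of handlebody knots always has a certificate of polynomial size checkable in polynomial time. In particular, unless* NP = PSPACE, *no polynomial in the size of two diagrams of the same handlebody knot bounds the number of Ishii's moves* [Is] *needed to connect them.*

On the side of upper bounds, Baroni [Ba] gave an algorithm for surfaces of genus two, and Lackenby [La2] proved a polynomial bound on Reidemeister moves for each fixed link type. On the side of lower bounds, NP-hardness is known for knot genus in 3-manifolds [AHT], Heegaard genus [BDS], embeddability in $\mathbb R^3$ [MRST], and moving between triangulations [TT]. Those problems concern a numerical bound or the existence of an embedding. The closest result we know for an equivalence problem is that the homeomorphism problem for 3-manifolds is at least as hard as graph isomorphism [La1]. We know of no earlier NP-hardness result for isotopy of knots, graphs or surfaces in $\mathbb S^3$.

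The proof starts from a 2-complex in $\mathbb S^3$ whose collapses simulate a Boolean formula. Collapses were used to encode formulas in [Ta], and 3-manifolds were built from formulas in [BDS]. Each solution of our formula selects a spatial graph in the complex, and changing one variable does not change its neighborhood.

The main point is the converse. The fundamental span determines an epimorphism from a free group onto the group of the complex. We show that this epimorphism remembers the solution up to a sequence of one-variable changes. Such epimorphisms have long been used to distinguish Heegaard splittings [LM]. We study them by folding trees [St, BF, We], and compare two folding sequences by a two-parameter argument in the spirit of [RSc].

The genus of our examples grows with the formula, and their complements may have compressible boundary. We make no claim about knots or about fixed genus, and we prove no upper bound.

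Section 2 fixes terminology and recalls the problem on formulas. Section 3 derives the epimorphism from the span. In Section 4 we construct the examples and state their properties. Section 5 introduces the invariant and uses it to finish the proofs.

## 2. Scenes and decision problems

We work in the PL category.

**Definition 2.1 (Scene [BPW]).** A *scene* is a triple $\mathcal S=(E,\Sigma,F)$, where $\Sigma\subset\mathbb S^3$ is a closed connected surface and $E,F$ are the closures of its two sides. Two scenes are *equivalent* if an ambient isotopy carries the first inside to the second. A *handlebody knot* is a scene in which $E$ is a handlebody.

**Definition 2.2 (Reducible, chiral, swappable).** We write $m\mathcal S$ for the mirror image, $-\mathcal S$ for $(F,\Sigma,E)$, and $\#$ for the connected sum of scenes. A scene is

- *reducible* if it is a sum of two scenes of positive genus;
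- *chiral* if it is not equivalent to $m\mathcal S$;
- *swappable* if it is equivalent to $-\mathcal S$.

A handlebody knot is input as a diagram of a spatial graph of which it is a regular neighborhood. A scene is input as a triangulated surface in $\mathbb R^3$ with rational vertices, with one side selected. For handlebody knots our construction produces either form.

**Definition 2.3 (Connected solutions).** Let $\Phi$ be a formula in conjunctive normal form. An *assignment* is a set of literals containing exactly one of $x,\bar x$ for each variable $x$. It is a *solution* if it meets every clause. We write $\alpha\sim\beta$ if $\alpha$ and $\beta$ are joined by a sequence of solutions in which consecutive terms differ in one variable.

**Theorem 2.4 (Gopalan–Kolaitis–Maneva–Papadimitriou [GKMP]).** *Given a 3-CNF formula and two solutions $\alpha,\beta$, deciding whether $\alpha\sim\beta$ is PSPACE-complete.*

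Call a formula with $n\geq2$ variables *normal* if no clause contains both $x$ and $\bar x$, every literal occurs more than $n$ times, and no two literals occur equally often.

**Lemma 2.5.** *The following problems are PSPACE-hard for normal formulas.*

(a) *Given solutions $\alpha,\beta$, decide whether $\alpha\sim\beta$.*

(b) *Given a solution $\alpha$ and a literal $\ell_0$, decide whether $\alpha\sim\beta$ for some solution $\beta\ni\ell_0$.*

*Proof.* To reduce (a) to (b), add a variable $u$ and the clauses $\bar u\vee\ell$ for $\ell\in\beta$. Start from $\alpha\cup\{\bar u\}$ and take $\ell_0=u$.

To make a formula normal, first delete its tautological clauses. Then add variables $w,w'$, the clauses $\ell\vee w$ for all old literals $\ell$, and the clauses $\bar w\vee w'$, $\bar w'\vee w$, $w$, $w'$. Repeating these suitably often gives the required numbers of occurrences. The new variables are forced to be true, so the solutions and the relation $\sim$ are unchanged. ∎

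## 3. A quotient of the fundamental span

The invariants of [BPW] examine the kernel of $\pi_1(\Sigma)\to\pi_1(E)$ from the outside. We examine the other kernel from the inside.

**Definition 3.1 (Span epimorphism).** Let $L(\mathcal S)$ be the free group obtained from $\pi_1(E)$ by killing its non-cyclic indecomposable free factors. Let $Q(\mathcal S)$ be the quotient of $L(\mathcal S)$ by the normal closure of the image of $\ker(\pi_1(\Sigma)\to\pi_1(F))$. The *span epimorphism* of $\mathcal S$ is the projection
$$L(\mathcal S)\to Q(\mathcal S).$$

For a handlebody knot, $L(\mathcal S)=\pi_1(E)$. A homeomorphism of $\mathbb S^3$ carrying one inside to another induces compatible isomorphisms of the groups $L$ and $Q$.

By van Kampen's theorem, the span epimorphism of $\mathcal S\#\mathcal S'$ is the free product of those of $\mathcal S$ and $\mathcal S'$.

**Lemma 3.2.** *Let $\mathcal S=(E,\Sigma,F)$ be a handlebody knot. Let $N\subset\mathbb S^3$ be obtained from a regular neighborhood of $E$ by attaching 2-handles. Suppose that each component of $F_0=\overline{\mathbb S^3\setminus N}$ has incompressible boundary of positive genus. Then the span epimorphism is the map $\pi_1(E)\to\pi_1(N)$ induced by inclusion.*

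*Proof.* We have $F=W\cup F_0$, where $W=\overline{N\setminus E}$ is a compression body. The surface $\partial F_0$ is $\pi_1$-injective on both sides, so $\pi_1(W)$ injects into $\pi_1(F)$. Hence the kernel of $\pi_1(\Sigma)\to\pi_1(F)$ is normally generated by the attaching curves of the 2-handles. ∎

In this situation $W$ is the characteristic compression body of $F$. Thus $F_0$ is determined by $F$ up to isotopy [Bo, Theorem 2.1].

## 4. Examples

Here we construct the scenes used in Theorem 1.1 and produce the required isotopies. The proofs of inequivalence are given in Section 5.

### 4.1. The complex of a formula

We glue planar surfaces to a collection of disjoint oriented circles. A *page* with *outputs* $c_1,\dots,c_r$ and *inputs* $u_1,\dots,u_d$ is an oriented sphere with $r+2d$ holes. One boundary component is identified homeomorphically with each output. Two are identified with each input, with opposite orientations.

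**Construction 4.1 (The complex $K$).** Let $\Phi$ be a normal formula with $n$ variables. Take a circle for every literal, denoted by the same symbol. For every clause $\ell_1\vee\dots\vee\ell_k$ take new circles $g_1,\dots,g_k$. Take one more circle $z$. The circles that are not literals are called *gates*. Attach the following pages.

- **(P1)** For every clause and every $j$, a page with output $g_j$ and input $\ell_j$. If $j>1$, also a page with output $g_j$ and input $g_{j-1}$.
- **(P2)** One page with output $z$, whose inputs are the last gates of all the clauses.
- **(P3)** For every variable $x$, a page with outputs $x,\bar x$ and input $z$, called the *switch* of $x$. We orient $x$ and $\bar x$ as boundary components of the switch.

We also need a *marked* version, depending on a literal $\ell_0$. Add a gate $q$ and a page with output $q$ and input $z$. Then treat $\ell_0\vee q$ as one more clause in (P1) and (P2).

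Choose a base point on each circle and a centre in each page. Join the centre to the base point on each boundary component of the page by disjoint arcs, called *spokes*. The spokes form a connected bipartite graph $\Gamma$, and each page cut along its spokes is a 2-cell. The *valence* of a circle is the number of spokes ending on it. It is always at least $3$.

Inputs cancel in homology, so the relations imposed by the pages are
$$[g]=0\ \text{ for every gate } g,\qquad [x]+[\bar x]=0\ \text{ for every variable } x. \tag{4.1}$$
In particular $b_1(K)=b_1(\Gamma)+n$.

The argument for the next lemma is that of Lafont [Laf].

**Lemma 4.2 (Rigidity).** *The complex $K$ is aspherical and $\pi_1(K)$ is one-ended. In the unmarked case, every automorphism of $\pi_1(K)$ sends each literal to a conjugate of itself or of its inverse.*

*Proof.* Give each page a hyperbolic metric with geodesic boundary components of length one. The universal cover $\widetilde K$ is then CAT$(-1)$, and hence contractible. It is a tree of lifted pages glued along lines. Choosing two pages at each line encountered produces convex hyperbolic planes, and every geodesic lies in such a plane.

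Let $\Pi$ be one of these planes. Any point of $\partial_\infty\widetilde K\setminus\partial_\infty\Pi$ lies on the arc at infinity of a half-plane that branches off $\Pi$ along one of the lines. This arc meets $\partial_\infty\Pi$ exactly in the endpoints of that line. So $\partial_\infty\widetilde K$ is connected, and $\pi_1(K)$ is one-ended.

Now remove the endpoints of a geodesic $\gamma\subset\Pi$. If $\gamma$ is not a lifted circle, each of the above arcs keeps an endpoint, so at most two components remain. If $\gamma$ is a lifted circle of valence $d$, apply the same argument to $d$ half-planes bounded by $\gamma$, one on each side. Exactly $d$ components remain.

An automorphism induces an equivariant homeomorphism of $\partial_\infty\widetilde K$. It therefore permutes the conjugacy classes of the circle groups and preserves their valences. A literal occurring $m$ times has valence $2m+1$, the gate $z$ has valence $2n+1$, and the other gates have valence $3$ or $4$. By normality, each literal is the only circle of its valence. ∎

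**Lemma 4.3.** *A polyhedral embedding $K\subset\mathbb R^3$ can be constructed in polynomial time.*

*Proof.* Ignore the inputs at first. Then a gate and its pages form a disk, or a sphere with the gate as equator, and a switch is an annulus. Realize these as surfaces of revolution in disjoint balls.

For each use of a circle $u$ as an input, add an annulus with both boundary circles on $u$, enclosing a thin solid torus. In the profile half-plane these annuli are small loops based at the point that sweeps out $u$. Place the loops side by side, outside any sphere.

Every page and every new annulus is accessible from the unbounded complementary region. Join each annulus to its page by a thin tube, using disjoint arcs in that region. Each such connected sum gives the page two more boundary components on $u$, oppositely oriented, and keeps it planar.

The result is $K$. The standard pieces and the tubes can be laid out with polynomially many triangles in a grid of polynomial size. ∎

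### 4.2. The complement

To apply Lemma 3.2 we add a knotted graph to $K$. This is a simple form of a device of Myers [My].

**Construction 4.4 (The complex $K^+$).** Let $Y$ be a component of the exterior of $K$ in $\mathbb S^3$. Its boundary is connected and contains one side of some page. Remove an open collar of $\partial Y$ and triangulate the remaining manifold $Y_0$.

Let $\Lambda_Y$ be the 1-skeleton of $Y_0$ together with two more edges. These start at two vertices of $\partial Y_0$, cross the collar vertically, and end at two points of a spoke of that page. Tie a small right-handed trefoil in every edge of $\Lambda_Y$.

Let $\Lambda$ be the union of the resulting graphs, and put $K^+=K\cup\Lambda$. Let $N$ be a regular neighborhood of $K^+$, and let $F_0=\overline{\mathbb S^3\setminus N}$.

This takes polynomial time, since $K$ is a subcomplex of a triangulation of $\mathbb S^3$ of polynomial size. The manifold $N$ is aspherical, and $\pi_1(N)$ is the free product of $\pi_1(K)$ and a free group.

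**Lemma 4.5.**

(a) *Every component of $F_0$ has incompressible boundary of positive genus.*

(b) *There is no orientation-reversing homeomorphism between two components of $F_0$, equal or not.*

*Proof.* Let $M$ be the exterior of $\Lambda_Y$ in $Y$ before the trefoils are tied, and let $R$ be $\partial Y$ with two disks removed. Then $M$ is obtained from $R\times[0,1]$ by attaching a neighborhood of the dual graph of the triangulation along disks. So $\pi_1(M)$ is free, and $R$ is $\pi_1$-injective.

Each edge $e$ of $\Lambda_Y$ gives a meridional annulus $A_e\subset\partial M$. The rest of $\partial M$ consists of $R$ and a sphere with holes around each vertex $v$ of $Y_0$. These spheres with holes are also $\pi_1$-injective. Otherwise the loop theorem would give a 2-sphere meeting $K\cup\Lambda_Y$ only in $v$, with edges on both sides. But $(K\cup\Lambda_Y)\setminus\{v\}$ is connected.

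The corresponding component of $F_0$ is
$$M'=M\cup\bigcup_e Z_e,$$
where $Z_e$ is a right-handed trefoil exterior and $A_e$ is identified with a meridional annulus of $\partial Z_e$.

(a) Suppose $\partial M'$ has a compressing disk $D$, and choose one meeting the annuli $A_e$ minimally. The usual innermost circle and outermost arc arguments show that $D\cap A_e$ consists of spanning arcs. Likewise, every arc of $\partial D$ in the annulus $\overline{\partial Z_e\setminus A_e}$ is spanning.

If $D$ meets some $A_e$, then a component of $D\cap Z_e$ is a disk whose boundary crosses the meridian of $\partial Z_e$, always in the same direction. This contradicts the incompressibility of $\partial Z_e$ in $Z_e$. So $D$ misses all the annuli and lies in $M$ or in some $Z_e$. Both are impossible by the injectivity just established. The genus is positive because $M'$ is not a ball.

(b) The group $\pi_1(M')$ is a graph of groups with one free vertex group, trefoil vertex groups, and edge groups generated by meridians. We claim that each edge group is closed under taking roots of nontrivial elements in both adjacent vertex groups. In the free group this holds because $e$ lies on a cycle of $K\cup\Lambda_Y$, so its meridian is primitive in homology. In the trefoil group it is seen by passing to the quotient $\mathrm{PSL}_2(\mathbb Z)$.

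It follows that an elliptic element and its nontrivial powers have the same fixed set in the Bass–Serre tree.

Consider a subgroup isomorphic to $\langle a,b\mid a^2=b^3\rangle$. If its centre were hyperbolic, the subgroup would act on a line with cyclic kernel, and so be solvable. Hence $a$, $b$ and $a^2=b^3$ have the same nonempty fixed set. The subgroup is therefore conjugate into some $\pi_1(Z_e)$.

Thus a homeomorphism between components of $F_0$ takes each $Z_e$ to a submanifold that is homotopic into some $Z_{e'}$. Push both into the interior. Their incompressible boundary tori can be isotoped apart [Wa], and the two submanifolds are then nested, since their groups are non-abelian. As the trefoil exterior is atoroidal, they are isotopic. But the trefoil exterior has no orientation-reversing self-homeomorphism. ∎

### 4.3. Handlebody knots

**Definition 4.6 (The handlebody knot of a solution).** For a solution $\alpha$ of $\Phi$, put
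$$\Gamma_\alpha=\Gamma\cup\Lambda\cup\bigcup_{\ell\in\alpha}\ell.$$
In the marked case, include the circle $q$ as well. Let $\mathcal S_\alpha=(E_\alpha,\Sigma_\alpha,F_\alpha)$ be the handlebody knot whose inside is a regular neighborhood of $\Gamma_\alpha$.

Suppose that a subcomplex $A\supset\Gamma$ of $K^+$ contains all the circles of a page $P$ except one output $c$. Then $A\cup c\cup P$ collapses to $A$, because the 2-cell of $P$ runs over $c$ once. We say that it arises from $A$ by *firing* $P$. Firing does not change the isotopy class of a regular neighborhood [RSa, Chapter 3].

**Lemma 4.7.** *The span epimorphism of $\mathcal S_\alpha$ is the map*
$$\varphi_\alpha:\pi_1(\Gamma_\alpha)\to\pi_1(K^+)$$
*induced by inclusion. The rank of $\pi_1(\Gamma_\alpha)$ is $b_1(K^+)$ in the unmarked case and $b_1(K^+)+1$ in the marked case. In the unmarked case, $F_\alpha$ is the boundary connected sum of the components of $F_0$.*

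*Proof.* Start from $\Gamma_\alpha$. In each clause choose a term $\ell_j$ whose circle is present, and fire pages with outputs $g_j,g_{j+1},\dots,g_k$. Fire the page with output $z$, and then all the switches. All literals are now present, so the remaining gates can be obtained by firing too.

The resulting subcomplex differs from $K^+$ only by 2-cells. So Lemmas 3.2 and 4.5(a) identify the span epimorphism. The ranks follow from (4.1).

Dually, $F_\alpha$ is obtained from $F_0$ by attaching 1-handles. In the unmarked case Alexander duality gives
$$b_1(F_\alpha)=b_1(\Gamma_\alpha)=b_1(K^+)=b_1(F_0).$$
Hence the handles join the components of $F_0$ in the pattern of a tree. ∎

The components of $F_0$ have connected boundary, so in the unmarked case all the $F_\alpha$ are homeomorphic. Their group is a free product of non-cyclic indecomposable groups, and therefore
$$L(-\mathcal S_\alpha)=Q(-\mathcal S_\alpha)=1. \tag{4.2}$$

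By Lemma 2.5, Theorem 1.1 follows from the next two statements.

**Theorem 4.8.** *In the unmarked case, the following are equivalent for solutions $\alpha,\beta$.*

(i) $\alpha\sim\beta$.

(ii) *$\mathcal S_\alpha$ and $\mathcal S_\beta$ are equivalent.*

(iii) *$\mathcal S_\alpha\#m\mathcal S_\beta$ is not chiral.*

(iv) *$\mathcal S_\alpha\#(-\mathcal S_\beta)$ is swappable.*

**Theorem 4.9.** *In the marked case, $\mathcal S_\alpha$ is reducible if and only if $\alpha\sim\beta$ for some solution $\beta\ni\ell_0$.*

One direction of each can be proved now.

**Lemma 4.10 (Changing a variable).** *In either case, if $\alpha\sim\beta$ then $\mathcal S_\alpha$ and $\mathcal S_\beta$ are equivalent. In the marked case, if $\ell_0\in\beta$ then $\mathcal S_\beta$ is reducible.*

*Proof.* Suppose $\alpha$ and $\beta$ differ only in $x$. No clause contains both $x$ and $\bar x$, so $\alpha\cap\beta$ meets every clause of $\Phi$. Starting from $\Gamma_\alpha\cap\Gamma_\beta$, we can therefore fire pages of types (P1) and (P2) until we reach a complex $A$ containing $z$.

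The union of $A$ and the switch of $x$ collapses both to $A\cup x$ and to $A\cup\bar x$. These in turn collapse to the two graphs $\Gamma_\alpha$ and $\Gamma_\beta$, which thus have isotopic neighborhoods.

Now let $\ell_0\in\beta$. Starting from $\Gamma_\beta$ with the loop $q$ removed, we can fire pages to reach a complex $A$ that contains $z$ but not $q$. Then $E_\beta$ is isotopic to a neighborhood of $A\cup q$. The page with output $q$ gives a disk in the exterior that meets the meridian disk of $q$ once. So $\mathcal S_\beta$ has an unknotted torus as a summand. Its genus exceeds one, so it is reducible. ∎

In particular (i) implies (ii). Statement (ii) implies (iii) and (iv) because $\#$ is commutative.

## 5. Invariants of an epimorphism

Throughout Sections 5.1 and 5.2 we fix a group
$$G=\pi_1(K)*G',$$
with $G'$ finitely generated, and an epimorphism $\varphi:L\to G$ from a free group of finite rank.

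The circles and pages make $\pi_1(K)$ a graph of groups over $\Gamma$, with infinite cyclic edge groups. Add a vertex with group $G'$, joined to the centre of some page by an edge with trivial group. Let $T$ be the Bass–Serre tree of this splitting of $G$. The *type* of an edge of $T$ is the spoke, or the extra edge, over which it lies.

### 5.1. Folds

**Definition 5.1 (Stage).** A *tree over $T$* is a simplicial $L$-tree $S$ with finitely many orbits of edges, together with a $\varphi$-equivariant map $S\to T$ taking edges to edges. Edges of $S$ inherit types from $T$. The tree is *initial* if its edge stabilizers are trivial.

If two adjacent edges $e,e'$ have the same image in $T$, we may *fold* them, identifying $he$ with $he'$ for all $h\in L$. The result is again a tree over $T$ [St, BF]. A *stage* is a tree obtained from an initial tree by finitely many folds.

**Definition 5.2 (Active, full, critical).** In a given stage,

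- a spoke is *active* if some $h\in L$ with $\varphi(h)\neq1$ fixes an edge of that type;
- a circle is *active* if some spoke ending on it is active;
- a page is *full* if all its spokes are active.

Write $\mathcal A(S)$ for the set of active spokes. A stage is *critical* if $z$ is inactive but becomes active after one more fold.

A fold identifies edges of only one type, and it can only enlarge stabilizers. Hence:

> $(\ast)$ A fold adds at most one spoke to $\mathcal A(S)$, namely the type of the folded edges, and removes none.

**Lemma 5.3.** *Every stage in which $z$ is inactive can be folded to a critical stage.*

*Proof.* Since $\varphi$ is onto, the map $L\backslash S\to G\backslash T$ is onto on fundamental groups. The two spokes joining a switch to $z$ form a cycle. So $S$ has an edge $e$ whose type ends on $z$.

Choose $h\in L$ such that $\varphi(h)$ generates the stabilizer of the image of $e$. Then $e$ and $he$ have the same image. If they are distinct, the path in $S$ beginning with $e$ and ending with $he$ has two consecutive edges with the same image. Folding these brings $e$ and $he$ closer. After finitely many folds $h$ fixes $e$, so $z$ is active. Stop one fold before $z$ first becomes active. ∎

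Call two critical stages $S,S'$ *neighbors* if each of the sets $\mathcal A(S)\setminus\mathcal A(S')$ and $\mathcal A(S')\setminus\mathcal A(S)$ has at most one element.

**Proposition 5.4 (Connectedness).** *Any two critical stages are joined by a finite chain of neighbors.*

*Proof.* *Step 1: Stages coming from the same initial tree.*

Let $a_1,\dots,a_r$ and $b_1,\dots,b_s$ be two sequences of folds of an initial tree, each first activating $z$ at its last term. Let $S_{ij}$ be the quotient by all the identifications made in $a_1,\dots,a_i$ and $b_1,\dots,b_j$. Adjacent edges stay adjacent or become equal in a quotient. So $S_{i+1,j}$ and $S_{i,j+1}$ each arise from $S_{ij}$ by at most one fold.

For $j<s$, let $i_j$ be the largest $i$ such that $z$ is inactive in $S_{ij}$. Put $i_s=-1$. Then
$$r-1=i_0\geq i_1\geq\dots\geq i_{s-1}\geq0.$$
For $j<s$, the stage $S_{ij}$ is critical if $i=i_j$ or if $i_{j+1}<i\leq i_j$.

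These points form a path from $(r-1,0)$ to $(0,s-1)$ with steps $(-1,0)$, $(0,1)$ and $(-1,1)$. The two ends of each step arise from a common stage by at most one fold each. By $(\ast)$ they are neighbors.

*Step 2: Maps between initial trees.*

Call two initial trees *related* if their critical stages are joined by chains. By Step 1 and Lemma 5.3 this is an equivalence relation. We claim that $S$ and $S'$ are related if there is an equivariant map $S\to S'$ over $T$ taking edges to edges.

If the map is not injective, it identifies two adjacent edges. They lie in different orbits, since $S'$ has trivial edge stabilizers. Folding them gives an initial tree that has fewer edge orbits and still maps to $S'$. So $S$ folds onto an invariant subtree $S_0\subset S'$.

Fold $S_0$ to a critical stage. The same folds can be performed in $S'$, where the edges outside $S_0$ keep trivial stabilizers. Thus $S$ and $S'$ have critical stages with the same active spokes, which proves the claim.

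*Step 3: All initial trees are related.*

Fix a basis of $L$. Every initial tree receives an equivariant map from a subdivision of the Cayley tree, taking edges to edges. So it suffices to compare subdivided Cayley trees over $T$. Such a tree is specified by a vertex $p\in T$ and, for each basis element $t$, an edge path $\gamma_t$ of positive length from $p$ to $\varphi(t)p$.

Two such trees with the same $p$ map to a common initial tree. It is obtained by replacing each edge of the Cayley tree, equivariantly, with a finite subtree of $T$ containing both corresponding paths.

Finally, let $\delta$ be a path from $p'$ to $p$. The tree specified by $p'$ and the paths $\delta\,\gamma_t\,(\varphi(t)\delta)^{-1}$ maps to the tree specified by $p$ and the $\gamma_t$, with a copy of $\delta$ attached at each original vertex. So $p$ can be changed as well. ∎

### 5.2. Defects

Homology forces the active circles to obey the logic of the formula.

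**Definition 5.5 (Defect).** A *defect* of a stage is either

- an active gate that is not the output of any full page; or
- a variable $x$ such that $x$ and $\bar x$ are both active but the switch of $x$ is not full.

**Lemma 5.6.** *A stage has at most $\operatorname{rank}L-b_1(G)$ defects.*

*Proof.* Given a defect, assign weight $w(c)=1$ to the gate in question, or to both literals of the variable in question. Assign weight $0$ to all other circles. We define a homomorphism to $\mathbb Q$ on each vertex group of the splitting of $G$.

On the group of a circle $c$, send the generator to $w(c)$. On $G'$ take zero.

On a page, a homomorphism amounts to a choice of values on the oriented boundary components with sum zero. Give a component attached to $c$ with degree $\pm1$ the value $\pm w(c)$. Inputs cancel in pairs, so the sum is zero unless the page has an output of weight one. Such a page is not full, by the definition of a defect. We correct the sum by changing the value on one boundary component whose spoke is inactive.

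The homomorphisms at the two ends of any active spoke agree on its group. Pull them back by $\varphi$ to the vertex stabilizers of the stage, using conjugation to identify stabilizers in $T$ with vertex groups. The resulting family is invariant under conjugation. It is compatible on every edge stabilizer, because $\varphi$ kills the stabilizers of edges whose type is not active. By the Bass–Serre presentation of $L$, it extends to a homomorphism $\theta_w:L\to\mathbb Q$.

For each active circle $c$, choose $h_c\in L$ fixing an edge whose type ends on $c$, with $\varphi(h_c)\neq1$. Then $\varphi(h_c)$ corresponds to $c^{m_c}$ for some $m_c\neq0$. Put
$$v_c=[h_c]/m_c\in H_1(L;\mathbb Q).$$
Then $\varphi_*(v_c)=[c]$ and $\theta_w(v_c)=w(c)$.

Associate $v_g$ to a defective gate $g$, and $v_x+v_{\bar x}$ to a defective variable $x$. By (4.1), these classes lie in the kernel of the surjection $H_1(L;\mathbb Q)\to H_1(G;\mathbb Q)$. The homomorphisms $\theta_w$ show that they are linearly independent. ∎

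Write $\lambda(S)$ for the set of active literals. A *partial solution* is a set of literals that meets every clause of $\Phi$ and contains no pair $x,\bar x$. All assignments extending a partial solution are solutions, and they lie in a single $\sim$-class, which we call its *class*.

**Lemma 5.7.** *Let $S$ be critical, and let $S^+$ be obtained from it by a fold that activates $z$. Suppose neither has a defect, except possibly $q$ in the marked case. Then $\lambda(S)$ is a partial solution. In the marked case, moreover, either $\ell_0\in\lambda(S)$ or at least two spokes ending on $q$ are active in $S$.*

*Proof.* No switch is full in $S$, since $z$ is inactive. So $\lambda(S)$ contains no pair $x,\bar x$.

In $S^+$ the gate $z$ is active and is not a defect, so the page (P2) is full. The only new active spoke ends on $z$. Hence the last gate of every clause is already active in $S$.

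If $g_j$ is active in $S$, one of the pages with output $g_j$ is full. So either the page with input $\ell_j$ is full, or $g_{j-1}$ is active. By descending induction, each clause has a term $\ell_j$ whose page is full, and two active spokes then end on $\ell_j$. This applies also to the clause $\ell_0\vee q$. ∎

**Lemma 5.8.** *If $S,S'$ are neighbors and $\lambda(S),\lambda(S')$ are partial solutions, then these have the same class.*

*Proof.* The set $\lambda(S)\setminus\lambda(S')$ has at most one element. So the two partial solutions conflict in at most one variable. They therefore have extensions that differ in at most one variable. ∎

**Definition 5.9 (Displayed circles).** The epimorphism $\varphi$ *displays* a set $X$ of circles if some basis of $L$ contains distinct elements $t_c$, for $c\in X$, such that $\varphi(t_c)$ is conjugate to $c^{\pm1}$.

**Lemma 5.10.** *If $\varphi$ displays $X$ and $z\notin X$, then all circles of $X$ are active in some critical stage.*

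*Proof.* Write $L$ as a graph of groups with trivial edge groups. It has a central vertex with trivial group, a leaf with group $\langle t_c\rangle$ for each $c\in X$, and a loop for each other basis element.

Map its Bass–Serre tree equivariantly to $T$. Send the vertex fixed by $t_c$ to a vertex over $c$ fixed by $\varphi(t_c)$, and send edges to paths of positive length. After subdivision this is an initial tree.

If $e$ is an edge at the vertex fixed by $t_c$, then $e$ and $t_ce$ have the same image. Folding them activates $c$ and no other circle. Do this for each $c\in X$, and then apply Lemma 5.3. ∎

**Theorem 5.11 (The class of an epimorphism).** *In the unmarked case, suppose $\operatorname{rank}L=b_1(G)$. If $\varphi$ displays a solution $\alpha$ and also displays a solution $\beta$, then $\alpha\sim\beta$.*

*Proof.* By Lemma 5.6 no stage has a defect. So $\lambda(S)$ is a partial solution for every critical stage $S$, by Lemma 5.7. Its class is independent of $S$, by Proposition 5.4 and Lemma 5.8. By Lemma 5.10, both $\alpha$ and $\beta$ occur as $\lambda(S)$. ∎

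**Theorem 5.12 (A redundant generator).** *In the marked case, suppose $\operatorname{rank}L=b_1(G)+1$. Suppose $\varphi$ displays $\alpha\cup\{q\}$ for a solution $\alpha$, and kills a nontrivial free factor of $L$. Then $\alpha\sim\beta$ for some solution $\beta\ni\ell_0$.*

*Proof.* Write $L=L_0*\langle t\rangle$ with $\varphi(t)=1$. The restriction $\varphi|_{L_0}$ is onto, and $\operatorname{rank}L_0=b_1(G)$. So a critical stage for $\varphi|_{L_0}$ has no defects. In it $q$ is inactive, because the only page with output $q$ has input $z$.

Enlarge the corresponding initial $L_0$-tree to an initial $L$-tree by adding a loop for $t$ to its quotient graph. Map the loop back and forth along an edge of $T$. The same folds then give a critical stage for $\varphi$ in which $q$ is inactive.

By Lemma 5.10 and Proposition 5.4, there is a chain of neighbors $S_0,\dots,S_k$ such that $\alpha\cup\{q\}$ is active in $S_0$ and $q$ is inactive in $S_k$. Truncate the chain so that $q$ is active in $S_i$ for all $i<k$.

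For $i<k$, the gate $q$ is a defect of $S_i$. It remains one after a fold that activates $z$, since its page has two spokes ending on $z$. By Lemma 5.6 there are no other defects. Lemmas 5.7 and 5.8 now show that $\lambda(S_0),\dots,\lambda(S_{k-1})$ are partial solutions in the class of $\alpha$.

Since $q$ is inactive in $S_k$, its neighbor $S_{k-1}$ has only one active spoke ending on $q$. Lemma 5.7 gives $\ell_0\in\lambda(S_{k-1})$. Let $\beta$ be any assignment extending $\lambda(S_{k-1})$. ∎

### 5.3. Using the invariant

The epimorphism $\varphi_\alpha$ of Lemma 4.7 displays $\alpha$ in the unmarked case and $\alpha\cup\{q\}$ in the marked case.

*Proof of Theorem 4.8.* It remains to show that each of (ii), (iii) and (iv) implies (i).

*Equivalence.* Assume (ii). There are an isomorphism $\psi:\pi_1(\Gamma_\beta)\to\pi_1(\Gamma_\alpha)$ and an automorphism $\theta$ of $G=\pi_1(K^+)$ such that
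$$\varphi_\alpha\circ\psi=\theta\circ\varphi_\beta. \tag{5.1}$$
Up to conjugacy, $\pi_1(K)$ is the only one-ended free factor of $G$. So $\theta$ carries it onto a conjugate of itself. By Lemma 4.2, $\theta$ preserves each literal up to conjugacy and inversion. Hence $\varphi_\alpha$ displays $\beta$ as well as $\alpha$, and Theorem 5.11 gives $\alpha\sim\beta$.

*Swappability.* By (4.2), the span epimorphism of $\mathcal S_\alpha\#(-\mathcal S_\beta)$ is $\varphi_\alpha$, and that of $(-\mathcal S_\alpha)\#\mathcal S_\beta$ is $\varphi_\beta$. So (iv) also yields (5.1), and hence (i).

*Chirality.* Assume (iii). Let $f$ be an orientation-reversing homeomorphism of $\mathbb S^3$ preserving the inside of $\mathcal S_\alpha\#m\mathcal S_\beta$. The span epimorphism of this sum is
$$\varphi=\varphi_\alpha*\varphi_\beta:L\to G=G_1*G_2,$$
where $G_1$ and $G_2$ are copies of $\pi_1(K^+)$. The map $f$ induces compatible automorphisms of $L$ and $G$. Call the latter $\theta$.

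The complement of the characteristic compression body in the outside is $F_0\sqcup mF_0$, and we may assume that $f$ preserves it. By Lemma 3.2, $G$ is the fundamental group of the exterior of $F_0\sqcup mF_0$. By Lemma 4.5(b), $f$ exchanges $F_0$ and $mF_0$.

Loops in $\partial F_0$ are conjugate into $G_1$, and loops in $\partial(mF_0)$ are conjugate into $G_2$. Some loop in $\partial F_0$, running along one side of a page, represents a nontrivial element of $\pi_1(K)\leq G_1$. Its image under $\theta$ is conjugate into $G_2$. So $\theta$ exchanges the conjugacy classes of the two one-ended free factors of $G$.

By Lemma 4.2, $\theta$ takes each literal of the second copy of $K$ to the same literal of the first copy, up to conjugacy and inversion. Write $G=\pi_1(K)*G'$ using the first copy. Then $\varphi$ displays both $\alpha$ and $\beta$, and $\operatorname{rank}L=b_1(G)$. Theorem 5.11 gives $\alpha\sim\beta$. ∎

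*Proof of Theorem 4.9.* One direction is Lemma 4.10. Conversely, suppose that $\mathcal S_\alpha$ is reducible. Then some sphere meets $E_\alpha$ in a single disk, which cuts $E_\alpha$ into two handlebodies of positive genus.

The surface $\partial F_0$ is incompressible in $F_\alpha$. After disk exchanges outside $E_\alpha$, we may therefore assume that the sphere lies in $N$. It is null-homologous in $N$, because $N$ is aspherical. So it does not separate components of $F_0$, and one of the two balls it bounds lies in $N$.

The part of $E_\alpha$ in this ball gives a nontrivial free factor of $\pi_1(E_\alpha)$ that is killed by $\varphi_\alpha$. Theorem 5.12 now applies. ∎

This completes the proof of Theorem 1.1.

**Remark 5.13.** The surfaces $\Sigma_\alpha$ are Heegaard surfaces of $N$, and the isotopies of Lemma 4.10 take place in $N$. The same proof therefore shows that, for compact submanifolds of $\mathbb S^3$, it is PSPACE-hard to decide whether two Heegaard splittings are isotopic, whether they are homeomorphic, and whether a given splitting is stabilized.
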